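\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem*{claim}{Claim}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\supp}{\operatorname{supp}}
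\newcommand{\id}{\text{\rm id}}
\newcommand{\rL}{\mathord{\text{\rm L}}}
\newcommand{\rE}{\mathord{\text{\rm E}}}
\newcommand{\rH}{\mathord{\text{\rm H}}}
\newcommand{\rZ}{\mathord{\text{\rm Z}}}
\newcommand{\Cao}{\mathcal C_{(\text{\rm AO})}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title[Uniqueness and nonuniqueness of prime factorization]{Uniqueness and nonuniqueness of prime factorization beyond full factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a ${\rm II_1}$ factor can have two inequivalent prime factorizations. More precisely, we construct two prime ${\rm II_1}$ factors, with nonseparable preduals, that are not stably isomorphic and become isomorphic after tensoring with any separable ${\rm II_1}$ factor that has property Gamma. In the opposite direction, we determine all tensor product decompositions of $\rL^\infty(X)\rtimes(\Gamma_1\times\cdots\times\Gamma_n)$ for every free ergodic nonsingular action of a product of torsion free hyperbolic groups in which each $\Gamma_i$ acts nonamenably. These factors always have a unique prime factorization, although they need not be full and can be of type ${\rm III_0}$.
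\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

A factor $M$ is \emph{prime} if it is not of type ${\rm I}$ and in every decomposition $M=P\ovt Q$, one of $P,Q$ is of type ${\rm I}$. Two factors are \emph{stably isomorphic} if their tensor products with $\B(\ell^2)$ are isomorphic. Ozawa and Popa \cite{OP03} proved that a tensor product of ${\rm II_1}$ factors of icc hyperbolic groups determines its prime components up to order and stable isomorphism. Houdayer and Isono \cite{HI15} extended this Unique Prime Factorization (UPF) theorem to their class $\Cao$, which contains the free Araki-Woods factors. Their assumption that the unknown components have states with large centralizer was removed in \cite{AHHM18}, and Connes's bicentralizer problem, which lay behind that assumption, has now been solved \cite{HM26}.

These theorems leave two basic questions. Is prime factorization always unique? And what happens for factors that are not full? The nonamenable factors in $\Cao$ are full, so none of them is of type ${\rm III_0}$. Without fullness, tensor components can be moved by approximately inner automorphisms, and Hoff \cite{Ho15} observed that uniqueness up to unitary conjugacy then fails. Uniqueness up to stable isomorphism can still hold.

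Our first main result answers the first question negatively for ${\rm II_1}$ factors.

\begin{letterthm}\label{thmA}
There exist prime ${\rm II_1}$ factors $M_0$ and $M_1$, with nonseparable preduals, that are not stably isomorphic and that satisfy
$$M_0\ovt N\cong M_1\ovt N$$
for every ${\rm II_1}$ factor $N$ with separable predual and property Gamma.

In particular, there is a ${\rm II_1}$ factor with two prime factorizations whose components cannot be matched up to stable isomorphism.
\end{letterthm}

To our knowledge, these are the first ${\rm II_1}$ factors with inequivalent prime factorizations. Full factors with no prime factorization at all were found by Isono and Marrakchi \cite{IM19}, and a UPF theorem for a class of nonseparable ${\rm II_1}$ factors containing the ultrapowers appears in \cite{UF26}. The nonseparability of $M_0$ and $M_1$ is essential to our proof. We do not decide whether a ${\rm II_1}$ factor with separable predual can have two inequivalent prime factorizations.

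Our other results answer the second question for a natural class of factors with separable predual.

\begin{notation}
Let $\Gamma=\Gamma_1\times\cdots\times\Gamma_n$ be a product of torsion free nonelementary hyperbolic groups. We call a nonsingular action $\Gamma\curvearrowright(X,\mu)$ on a standard measure space \emph{admissible} if it is free and ergodic and $\rL^\infty(X)\rtimes\Gamma_i$ is nonamenable for every $i$. Every free ergodic probability measure preserving (pmp) action is admissible.

For $S\subset\{1,\dots,n\}$, put $\Gamma_S=\prod_{i\in S}\Gamma_i$ and $A_S=\rL^\infty(X)^{\Gamma_{S^c}}$. We say that $S$ is \emph{splitting} if $\rL^\infty(X)=A_S\ovt A_{S^c}$. In that case the action is a product of actions $\Gamma_S\curvearrowright X_S$ and $\Gamma_{S^c}\curvearrowright X_{S^c}$, and $\rL^\infty(X)\rtimes\Gamma=M_S\ovt M_{S^c}$ with $M_S=A_S\rtimes\Gamma_S$.
\end{notation}

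\begin{letterthm}\label{thmB}
Let $\Gamma\curvearrowright(X,\mu)$ be any admissible action and put $M=\rL^\infty(X)\rtimes\Gamma$. Assume that $M=P\ovt Q$. Then there exist a splitting set $S$ and an automorphism $\theta$ of $M$ fixing $\rL^\infty(X)$ pointwise such that $P$ is stably unitarily conjugate to $\theta(M_S)$. In particular, $P$ is stably isomorphic to $M_S$ and $Q$ is stably isomorphic to $M_{S^c}$.
\end{letterthm}

Stable unitary conjugacy is recalled in Section \ref{preliminaries}. No assumption is made on $P$ and $Q$, on the type of $M$, or on strong ergodicity.

\begin{letterthm}\label{thmC}
Let $\Gamma\curvearrowright(X,\mu)$ be any admissible action. The minimal nonempty splitting sets $S_1,\dots,S_m$ partition $\{1,\dots,n\}$, the factors $M_{S_j}$ are prime and
$$\rL^\infty(X)\rtimes\Gamma=M_{S_1}\ovt\cdots\ovt M_{S_m}.$$
If this factor is stably isomorphic to a tensor product of prime factors $P_1\ovt\cdots\ovt P_k$, then $k=m$ and, after reordering, $P_j$ is stably isomorphic to $M_{S_j}$ for all $j$.
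\end{letterthm}

For pmp actions, the closest earlier results are those of Hoff \cite{Ho15} and Drimbe \cite{Dr19}. Drimbe classified the tensor product decompositions when the groups $\Gamma_i$ have property (T), proved primeness when every $\Gamma_i$ acts ergodically, and obtained a UPF theorem for a class of factors with property Gamma. For a class of McDuff factors, a factorization that is unique up to automorphisms was obtained in \cite{IM19}. The case $n=1$ of Theorem \ref{thmC} is the primeness theorem of \cite{Oz04,HV12}.

We know of no earlier UPF theorem that allows prime components of type ${\rm III_0}$. To obtain such components, let $\F_2$ act diagonally on the product of a Bernoulli shift and an ergodic $\Z$-space of type ${\rm III_0}$, using a surjection $\F_2\to\Z$. By Theorem \ref{thmC}, a finite tensor product of the resulting factors determines each of them up to isomorphism, and hence determines each of their flows of weights.

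The same operation explains both the positive and the negative results: fixing the value of an auxiliary variable in an identity between cocycles. To prove Theorem \ref{thmB}, we follow \cite{IM19} and study the automorphism of $M\ovt M$ that exchanges the two copies of $P$. The unique Cartan theorem of Houdayer and Vaes \cite{HV12} and a boundary argument identify this automorphism up to a $1$-cocycle. We remove the cocycle by writing an identity in four copies of $M$ and fixing the variables in two of them. Fubini's theorem allows this because $\Gamma$ is countable.

To prove Theorem \ref{thmA}, we build a $2$-cocycle of an uncountable group that becomes a coboundary once an auxiliary random variable is adjoined. Property Gamma provides this variable. Its value can no longer be fixed, and we use concentration of measure to show that the $2$-cocycle itself is not a coboundary. The idea that concentration prevents almost everywhere identities from holding simultaneously comes from \cite{GTW03}. Crossed products by groups of cardinality continuum were used to obstruct tensorial absorption in \cite{FHKT13}.

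\tableofcontents

\section{Preliminaries}\label{preliminaries}

\subsection*{Tensor factors and flips}

A subfactor $P\subset M$ is a \emph{tensor factor} if $M=P\ovt P^c$, where $P^c=P'\cap M$. Two tensor factors $P,Q$ are \emph{stably unitarily conjugate}, written $P\sim Q$, if there are type ${\rm I}_\infty$ factors $F_1,F_2$ and a unitary $u\in M\ovt F_1\ovt F_2$ such that $u(P\ovt F_1)u^*=Q\ovt F_1$. Then $P$ is stably isomorphic to $Q$, and $P^c$ is stably isomorphic to $Q^c$.

We denote by $\sigma_P\in\Aut(M\ovt M)$ the automorphism that exchanges the two copies of $P$ and fixes the two copies of $P^c$. It commutes with $\sigma_M$, and $\sigma_{P^c}=\sigma_M\sigma_P$. Let $\sigma_P^{ij}\in\Aut(M^{\ovt k})$ denote $\sigma_P$ acting in the positions $i,j$. The map $(ij)\mapsto\sigma_P^{ij}$ extends to an action of $\mathfrak S_k$.

\begin{prop}[{\cite[Section 3]{IM19}}]\label{flip criterion}
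For tensor factors $P,Q\subset M$, we have $P\sim Q$ if and only if $\sigma_P\sigma_Q$ is inner.
\end{prop}

\begin{lem}\label{stable}
Let $M$ be a factor that is stably isomorphic to $P_1\ovt\cdots\ovt P_k$, where no $P_j$ is of type ${\rm I}$. Then $M\cong P_1'\ovt\cdots\ovt P_k'$ with $P_j'$ stably isomorphic to $P_j$. In particular, primeness is invariant under stable isomorphism.
\end{lem}

\begin{proof}
If $M$ is infinite, take $P_j'=P_j\ovt\B(\ell^2)$. If $M$ is finite, every $P_j$ is semifinite. Replace each $P_j$ by a finite corner, and then replace the first one by a suitable amplification.
\end{proof}

\subsection*{Equivalence relations and cocycles}

All equivalence relations are countable and nonsingular, and are defined on standard probability spaces. Let $\cR$ be such a relation on $X$. We write $[\cR]$ for its full group, $\rZ^1(\cR)$ for its group of $\T$-valued cocycles and $\rH^1(\cR)$ for the quotient by the coboundaries $\partial\phi(y,x)=\phi(y)\overline{\phi(x)}$.

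Each $c\in\rZ^1(\cR)$ defines an automorphism $\theta_c$ of $\rL(\cR)$ that fixes $\rL^\infty(X)$ pointwise. There is also a canonical homomorphism $\Delta\mapsto\widehat\Delta$ from $\Aut(\cR)$ to $\Aut(\rL(\cR))$. By \cite{FM75}, every automorphism of $\rL(\cR)$ that globally preserves $\rL^\infty(X)$ is uniquely of the form $\widehat\Delta\theta_c$. It is inner if and only if $\Delta\in[\cR]$ and $c$ is a coboundary. We have
\begin{equation}\label{composition}
\widehat{\Delta}_2\theta_{c_2}\,\widehat{\Delta}_1\theta_{c_1}=\widehat{\Delta_2\Delta_1}\,\theta_{(c_2\circ\Delta_1)c_1}.
\end{equation}

Let $\omega:\cR\to\Lambda$ be a cocycle into a countable group. A measurable map $\xi$ from $X$ to a $\Lambda$-space is \emph{$\cR$-equivariant} if $\xi(y)=\omega(y,x)\xi(x)$ for almost all $(y,x)\in\cR$. The \emph{Mackey range} of $\omega$ is the algebra of all $F\in\rL^\infty(X\times\Lambda)$ satisfying $F(y,\omega(y,x)g)=F(x,g)$, with $\Lambda$ acting by right translation. The following facts are immediate from the definition.
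\begin{itemize}
\item Up to equivariant isomorphism, the Mackey range is unchanged when $\omega$ is replaced by a cohomologous cocycle or composed with an automorphism of $\cR$.
\item If $\cR$ is ergodic, then $\Lambda$ acts ergodically on the Mackey range.
\item The Mackey range of $\omega_1\times\omega_2:\cR_1\times\cR_2\to\Lambda_1\times\Lambda_2$ is the tensor product of those of $\omega_1$ and $\omega_2$.
\item For a free action $\Lambda\curvearrowright X$, the \emph{tautological} cocycle $\omega(gx,x)=g$ has Mackey range $\rL^\infty(X)$.
\end{itemize}

For an action of a group $\Sigma$ on an abelian von Neumann algebra $A$, we write cocycles as families $(b_g)_{g\in\Sigma}$ in $\cU(A)$ such that $b_{gh}=b_g\,g(b_h)$. The next lemma is a special case of Popa's weak mixing argument \cite{Po05}.

\begin{lem}\label{weak mixing}
Let $\Sigma\curvearrowright X$ be an ergodic pmp action of a countable group, and let $\Sigma\curvearrowright Y_1,Y_2$ be weakly mixing pmp actions.
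\begin{enumerate}
\item A cocycle on $X$ that is a coboundary on $X\times Y_1$ is a coboundary on $X$.
\item Let $b$ and $b'$ be cocycles on $X\times Y_1$ and $X\times Y_2$ that are cohomologous on $X\times Y_1\times Y_2$. Then $b$ is cohomologous to a cocycle on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Only countably many functions are involved, so we may assume that all spaces are standard.

$(1)$ If $\phi\,g(\overline\phi)$ depends only on $x$ for every $g$, then $\phi(x,y)\overline{\phi(x,y')}$ is invariant and hence constant. Its integral is nonnegative and its modulus is $1$, so it equals $1$. Thus $\phi$ depends only on $x$.

$(2)$ Write $b_g\overline{b'_g}=\phi\,g(\overline\phi)$. The function
$$\phi(x,y_1,y_2)\,\overline{\phi(x,y_1',y_2)}\,\phi(x,y_1',y_2')\,\overline{\phi(x,y_1,y_2')}$$
is invariant and has nonnegative integral, so it equals $1$. Fixing $y_1',y_2'$, we get $\phi=\phi_1(x,y_1)\phi_2(x,y_2)$. The cocycle $b_g\,\overline{\phi_1}\,g(\phi_1)=b'_g\,\phi_2\,g(\overline{\phi_2})$ then depends only on $x$.
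\end{proof}

\subsection*{Cartan subalgebras and primeness}

We use the following three theorems. The first one extends the pmp case due to Popa and Vaes \cite{PV12}.

\begin{thm}[{\cite[Theorem A]{HV12}}]\label{Cartan HV}
For every admissible action $\Gamma\curvearrowright X$, the algebra $\rL^\infty(X)$ is the unique Cartan subalgebra of $\rL^\infty(X)\rtimes\Gamma$ up to unitary conjugacy.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{Io12}}]\label{Cartan Io}
Let $G$ be the free product of two countably infinite groups and $G\curvearrowright Z$ any free ergodic pmp action. Then $\rL^\infty(Z)\rtimes G$, and hence each of its amplifications, has a unique Cartan subalgebra up to unitary conjugacy.
\end{thm}

\begin{thm}[\cite{CH08}]\label{prime CH}
Let $P=P_1*_BP_2$ be a tracial amalgamated free product with separable predual, where $B$ is abelian and $B\neq P_1,P_2$. If $P$ is a nonamenable factor, then $P$ is prime.
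\end{thm}

\subsection*{Hyperbolic groups}

Let $\Lambda$ be a torsion free nonelementary hyperbolic group and $\overline\Lambda=\Lambda\cup\partial\Lambda$ its Gromov compactification. We need the following standard facts.
\begin{itemize}
\item[(H1)] The conjugation action on $\Lambda$ and the usual action on $\partial\Lambda$ together form a continuous action on $\overline\Lambda$. There is an equivariant Borel map $\overline\Lambda\setminus\{1\}\to\partial\Lambda$: it is the identity on $\partial\Lambda$ and sends a group element to its attracting fixed point.
\item[(H2)] The action on the space of triples of distinct points of $\partial\Lambda$ is free and proper. Hence this space admits an equivariant Borel map to $\Lambda$, where $\Lambda$ acts on itself by left translation.
\item[(H3)] The action on $\partial\Lambda$ is topologically amenable \cite{Ad94a,BO08}. Hence a nonsingular action of $\Lambda$ with an equivariant map to $\Prob(\partial\Lambda)$ is amenable.
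\end{itemize}

\section{Invariant cohomology classes of the tail relation}\label{tail}

For $n\geq1$, put $F_n=\{1,\dots,2^n\}$ and $\Omega_n=\{\pm1\}^{\{0\}\cup F_n}$. In this section, $X=\prod_{n\geq1}\Omega_n$ with the uniform product measure $\mu$. We call $x_n=(x_{n,i})_i$ the $n$th \emph{block} of $x$, and we put
$$d(x,y)=\sum_{n\geq1}2^{-n}\,\bigl|\{i\in F_n:x_{n,i}\neq y_{n,i}\}\bigr|\in[0,+\infty].$$
For a finite set $J$ of positive integers, put $\Omega_J=\prod_{n\in J}\Omega_n$. We let $\Sym(\Omega_J)$ act on $X$ by leaving the other blocks unchanged. We denote by $\cT_J$ its orbit equivalence relation, and by $\rE_J$ the conditional expectation that averages over the blocks in $J$. The countable group $\Sigma=\bigcup_J\Sym(\Omega_J)$ acts ergodically, and its orbit equivalence relation is the tail relation $\cT$.

Let $\cC$ be the set of all transformations $\xi=\prod_kg_k$ of $X$ such that $g_k\in\Sym(\Omega_{J_k})$ for pairwise disjoint finite sets $J_k$ and
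$$\int_Xd(x,\xi x)\,{\rm d}\mu(x)<+\infty.$$
The set $\cC$ is uncountable. Its elements preserve $\mu$ and normalize $\Sigma$, so they act on the cocycles of $\Sigma\curvearrowright X$ by $(\xi\cdot b)_g=\xi(b_{\xi^{-1}g\xi})$. The main result of this section is the following.

\begin{thm}\label{invariant classes}
Let $b$ be a $\T$-valued cocycle of $\Sigma\curvearrowright X$. If $\xi\cdot b$ is cohomologous to $b$ for every $\xi\in\cC$, then $b$ is a coboundary.
\end{thm}

We first prove two lemmas.

\begin{lem}\label{matching}
Let $K$ be a finite set and let $w_i\geq0$ for $i\in K$. Equip $C=\{\pm1\}^K$ with the pseudometric $d_w(x,y)=\sum_{i:\,x_i\neq y_i}w_i$. For every partition $C=C_+\sqcup C_-$ into sets of equal size, there is an involution $g$ of $C$ exchanging $C_+$ and $C_-$ such that the average of $d_w(x,gx)$ is at most $(\sum_iw_i^2)^{1/2}$.
\end{lem}

\begin{proof}
By Birkhoff's theorem on doubly stochastic matrices, the least average cost of a bijection $C_+\to C_-$ is the transportation distance between the uniform measures on $C_+$ and $C_-$. By Kantorovich duality, this is the supremum of $2\int u\varepsilon$ over all $1$-Lipschitz real functions $u$, where $\varepsilon=\pm1$ on $C_\pm$ and the integral is the average over $C$. Since $\int\varepsilon=0$, we have $\int u\varepsilon\leq\operatorname{Var}(u)^{1/2}$. The Poincar\'e inequality on the cube gives $\operatorname{Var}(u)\leq\frac14\sum_iw_i^2$.
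\end{proof}

\begin{lem}\label{product cocycle}
Let $(J_k)_k$ be pairwise disjoint finite sets, and let $h_k:X\to\T$ depend only on the blocks in $J_k$. If the cocycle $\prod_k\partial h_k$ of $\cT$ is a coboundary, then $|\int h_k\,{\rm d}\mu|\to1$.
\end{lem}

\begin{proof}
At each point of $\cT$, only finitely many terms of the product differ from $1$. If the product equals $\partial\phi$, then $\phi\overline{h_k}$ is $\cT_{J_k}$-invariant. Hence $\|\rE_{J_k}(\phi)\|_2=|\int h_k\,{\rm d}\mu|$. Since the sets $J_k$ are disjoint, $\rE_{J_k}(\phi)\to\phi$ in $\rL^2(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariant classes}]
For almost every $x$, the map $g\mapsto b_g(x)$ is a character of the stabilizer $\Sigma_x$. An element of $\Sym(\Omega_{[1,n]})$ that fixes $x$ is an even permutation of $\Omega_{[1,n+1]}$ that fixes the image of $x$. Thus $\Sigma_x$ is a union of perfect alternating groups, and the character is trivial. We may therefore regard $b$ as a cocycle of $\cT$, by putting $b(x,g^{-1}x)=b_g(x)$.

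We first choose a convenient representative of the class of $b$. Since $\cT_{[1,n]}$ has finite classes, $b=\partial\phi_n$ on $\cT_{[1,n]}$ for some $\phi_n:X\to\T$. Put $\phi_0=1$ and $\psi_n=\phi_n\overline{\phi_{n-1}}$. Then $\psi_n$ depends only on the blocks of index at least $n$, and $b=\prod_n\partial\psi_n$. Choose an increasing sequence $r_n\geq n$ and functions $\psi_n':X\to\T$, depending only on the blocks in $[n,r_n]$, such that $\|\psi_n-\psi_n'\|_1\leq2^{-n}$. The product $\prod_n\psi_n\overline{\psi_n'}$ converges almost everywhere, so $\prod_n\partial\psi_n'$ is cohomologous to $b$. We may thus assume that $\psi_n=\psi_n'$. Now $b$ is defined everywhere on $\cT$, and $b=\partial\Phi_n$ on $\cT_{[1,n]}$, where $\Phi_n=\psi_1\cdots\psi_n$.

Assume by contradiction that $b$ is not a coboundary. We show that
\begin{equation}\label{vanishing averages}
\lim_{n\to\infty}\|\rE_{[m,n]}(\Phi_n)\|_2=0\quad\text{for every }m\geq1.
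\end{equation}
The function $\overline{\Phi_n}\,\rE_{[m,n]}(\Phi_n)$ is the orthogonal projection of $1$ onto the space of all $k\in\rL^2(X)$ that satisfy $k(x)=b(y,x)k(y)$ on $\cT_{[m,n]}$. These spaces decrease with $n$. If \eqref{vanishing averages} fails, their intersection contains some $k\neq0$. Then $|k|$ depends only on the first $m-1$ blocks, so it is a nonzero constant on a cylinder obtained by fixing these blocks. The restriction of $b$ to this cylinder is therefore a coboundary. Since the cylinder meets every $\cT$-class, $b$ is a coboundary. This proves \eqref{vanishing averages}.

\begin{claim}
For all $\ell\geq1$ and $\varepsilon>0$, there exist a finite set $J\subset(\ell,+\infty)$ and an involution $g\in\Sym(\Omega_J)$ such that the function $h(x)=b(gx,x)$ depends only on the blocks in $J$ and
$$\int d(x,gx)\,{\rm d}\mu(x)\leq\varepsilon,\qquad 0\leq\int h\,{\rm d}\mu\leq\frac{15}{16}.$$
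\end{claim}

\begin{proof}[Proof of the Claim]
Choose $m>r_\ell$ such that $\sum_{k\geq m}2^{-k}\leq\varepsilon^2$. By \eqref{vanishing averages}, choose $n\geq m$ such that $\|\rE_{[m,n]}(\Phi_n)\|_2^2\leq1/2$. Put $J=[\ell+1,r_n]$ and $\Psi=\psi_{\ell+1}\cdots\psi_n$, which is a function on $\Omega_J$. As $\Phi_\ell$ does not depend on the blocks in $[m,n]$, we have $b=\partial\Psi$ on $\cT_{[m,n]}$ and $\|\Psi-\rE_{[m,n]}(\Psi)\|_2^2\geq1/2$. Hence the real or the imaginary part $f$ of $\Psi$ satisfies $\|f-\rE_{[m,n]}(f)\|_2^2\geq1/4$.

For each value of the blocks in $J\setminus[m,n]$, split the cube $\Omega_{[m,n]}$ into two halves on which $f$ is respectively at least and at most a median $t$. Apply Lemma \ref{matching} with the weights that define $d$. The sum of their squares is $\sum_{k=m}^n2^{-k}\leq\varepsilon^2$. We obtain a fixed point free involution $g'\in\Sym(\Omega_J)$ that changes only the blocks in $[m,n]$ and satisfies $\int d(x,g'x)\,{\rm d}\mu\leq\varepsilon$. On each cube, $|f(g'x)-f(x)|\geq|f(x)-t|$. Therefore
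$$\|\Psi\circ g'-\Psi\|_2^2\geq\|f-\rE_{[m,n]}(f)\|_2^2\geq\frac14.$$

Write $g'$ as a product of disjoint transpositions. Let $g$ be the product of the half of them that contribute most to the left hand side. Then $\|\Psi\circ g-\Psi\|_2^2\geq1/8$, and $g$ fixes half of the points. The function $h=(\Psi\circ g)\overline\Psi$ satisfies $h\circ g=\overline h$, so its integral is real. This integral is nonnegative because $h=1$ on half of the space. It equals $1-\frac12\|\Psi\circ g-\Psi\|_2^2$, which is at most $15/16$.
\end{proof}

Apply the Claim repeatedly, with $\varepsilon=2^{-k}$, to obtain pairwise disjoint sets $J_k$, involutions $g_k$ and functions $h_k$. Then $\xi=\prod_kg_k$ is an involution in $\cC$. Put $\xi_K=g_1\cdots g_K$. The cocycle identity gives $b(\xi_Kx,x)=h_1(x)\cdots h_K(x)$.

Fix $(y,x)\in\cT$. There is an $n$ such that $(\xi y,\xi x)$ and all the pairs $(\xi_Ky,\xi_Kx)$ belong to $\cT_{[1,n]}$. Since $\Phi_n$ depends on finitely many blocks, $b(\xi y,\xi x)=b(\xi_Ky,\xi_Kx)$ for all large $K$. Hence
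$$b(\xi y,\xi x)\,\overline{b(y,x)}=\prod_k\partial h_k(y,x).$$
The left hand side is a coboundary by assumption. This contradicts Lemma \ref{product cocycle}.
\end{proof}

\section{Cocycles of product equivalence relations}\label{products}

\subsection*{Cocycles with values in hyperbolic groups}

The next proposition is a nonsingular version of a familiar rigidity property of commuting actions (see \cite{HK05}). Its proof combines the boundary argument of Adams \cite{Ad94b} with the use of the conjugation action on $\overline\Lambda$, as in \cite{Oz04}.

\begin{prop}\label{dichotomy}
Let $\cR_1,\cR_2$ be ergodic equivalence relations on $(X_1,\mu_1)$ and $(X_2,\mu_2)$. Let $\omega:\cR_1\times\cR_2\to\Lambda$ be a cocycle into a torsion free nonelementary hyperbolic group. Assume that there is no $(\cR_1\times\cR_2)$-equivariant map $X_1\times X_2\to\Prob(\partial\Lambda)$. Then $\omega$ is cohomologous to a cocycle that factors through $\cR_1$ or through $\cR_2$.
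\end{prop}

\begin{proof}
We regard $\cR_1$ and $\cR_2$ as subrelations of $\cR_1\times\cR_2$, and fix countable groups $G_j\subset[\cR_j]$ that generate $\cR_j$. If $\xi$ is $\cR_1$-equivariant and $h\in G_2$, the \emph{translate}
$$\xi^h(x,y)=\omega\bigl((x,y),(x,hy)\bigr)\,\xi(x,hy)$$
is again $\cR_1$-equivariant. The same holds with the indices exchanged. Assume by contradiction that the conclusion fails.

\smallskip\noindent\emph{Step 1: for $j=1,2$, every $\cR_j$-equivariant map $\xi:X_1\times X_2\to\ell^2(\Lambda)$ is zero.}
Here $\Lambda$ acts by left translation. By symmetry, take $j=1$ and suppose that $\xi\neq0$. By ergodicity, almost every point has a translate $\xi^h$ that does not vanish at it. Taking the first such $h$ in an enumeration of $G_2$, we get an $\cR_1$-equivariant map that vanishes nowhere. The set where its modulus is maximal is an equivariant nonempty finite subset of $\Lambda$. Since $\Lambda$ is torsion free, it acts freely on such subsets, so we get an $\cR_1$-equivariant map to $\Lambda$. After passing to a cohomologous cocycle, $\omega$ is thus trivial on $\cR_1$. Then $\omega((x,hy),(x,y))$ is $\cR_1$-invariant in $x$, and hence independent of $x$. So $\omega$ factors through $\cR_2$, a contradiction.

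\smallskip\noindent\emph{Step 2: there is a nonzero $\cR_2$-equivariant map from $X_1\times X_2$ to the positive measures of mass at most $1$ on $\partial\Lambda$.}
For $(x,x')\in\cR_1$ and $h\in G_2$, put
$$\lambda_{x,x'}(y)=\omega\bigl((x,y),(x',y)\bigr),\qquad\omega_x(h,y)=\omega\bigl((x,hy),(x,y)\bigr).$$
The cocycle identity gives
\begin{equation}\label{square}
\lambda_{x,x'}(hy)=\omega_x(h,y)\,\lambda_{x,x'}(y)\,\omega_{x'}(h,y)^{-1}.
\end{equation}
Let $K\subset X_1$ be nonnull. For $x\in X_1$, consider the closed convex hull in $\rL^2(X_2,\ell^2(\Lambda))$ of the vectors $y\mapsto\delta_{\lambda_{x,x'}(y)}$, where $x'\in K$ is equivalent to $x$. Its element of minimal norm depends measurably and equivariantly on $x$, so it is zero by Step 1. Pairing with the constant function $\delta_1$, we find for almost every $x$ an equivalent point $x'\in K$ such that
\begin{equation}\label{far}
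\mu_2\bigl(\{y:\lambda_{x,x'}(y)=1\}\bigr)\leq\frac12.
\end{equation}

The space of measurable maps $X_2\to\Lambda$ is separable for convergence in measure. So for each $n$, there is a countable partition of $X_1$ with the following property: if $x,x'$ lie in the same piece and $h$ is among the first $n$ elements of $G_2$, then $\omega_x(h,\cdot)$ and $\omega_{x'}(h,\cdot)$ agree outside a set of measure $1/n$. Choose measurably a point $x'=t_n(x)$, equivalent to $x$ and in the same piece, such that \eqref{far} holds. Put $\lambda_n(x,y)=\lambda_{x,t_n(x)}(y)$. By \eqref{square}, for every $h\in G_2$, the equality
$$\lambda_n(x,hy)=\omega_x(h,y)\,\lambda_n(x,y)\,\omega_x(h,y)^{-1}$$
holds outside a set whose measure tends to $0$.

Let $\nu:X_1\times X_2\to\Prob(\overline\Lambda)$ be a weak$^*$ limit point of the maps $\delta_{\lambda_n}$ in the dual of $\rL^1(X_1\times X_2,{\rm C}(\overline\Lambda))$. Then $\nu$ is $\cR_2$-equivariant for the action in (H1). Since $\{1\}$ is open and closed in $\overline\Lambda$, \eqref{far} shows that the integral of $\nu(x,y)(\{1\})$ is at most $1/2$. Restrict $\nu$ to $\overline\Lambda\setminus\{1\}$ and push it forward to $\partial\Lambda$ by (H1). This gives the required map.

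\smallskip\noindent\emph{Step 3: conclusion.}
Let $\mathcal V$ be the set of all $\cR_2$-equivariant maps to the positive measures of mass at most $1$ on $\partial\Lambda$. If $\nu\in\mathcal V$, then by (H2), the restriction of $\nu^{\otimes3}$ to the distinct triples yields an $\cR_2$-equivariant map to $\ell^1(\Lambda)\subset\ell^2(\Lambda)$. This map is zero by Step 1. Hence $\supp\nu(x,y)$ has at most two points almost everywhere.

The set $\mathcal V$ is closed under countable convex combinations. So some $\nu\in\mathcal V$ maximizes the integral of $|\supp\nu(x,y)|$, and its support contains the support of any other element of $\mathcal V$ almost everywhere. Applying this to the translates of $\nu$ by $G_1$, we see that $\supp\nu$ is $(\cR_1\times\cR_2)$-equivariant. It is nonempty almost everywhere, by Step 2 and ergodicity. The uniform probability measure on $\supp\nu(x,y)$ now contradicts our assumption.
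\end{proof}

\subsection*{Flips that differ by a cocycle}

The next proposition holds for arbitrary ergodic equivalence relations.

\begin{prop}\label{untwisting}
Let $\cE,\cF$ be ergodic equivalence relations, and put $\cR=\cE\times\cF$ and $M=\rL(\cR)=\rL(\cE)\ovt\rL(\cF)$. Let $P\subset M$ be a tensor factor. Assume that $\sigma_P=\sigma_{\rL(\cE)}\theta_c$ modulo inner automorphisms, for some $c\in\rZ^1(\cR\times\cR)$. Then $P\sim\theta_e(\rL(\cE))$ for some $e\in\rZ^1(\cR)$.
\end{prop}

\begin{proof}
We write cohomology classes additively. We use variables $a_j$ for copies of $\cE$ and $b_j$ for copies of $\cF$. An expression such as $c(a_3,b_1,a_2,b_4)$ denotes the pullback of the class of $c$ under the indicated coordinate projection.

Suppose that a finite sum of such pullbacks is zero. After choosing representatives, the sum is a coboundary $\partial\phi$. By Fubini's theorem, we may restrict this equality to almost any fixed value of some of the variables. We call this \emph{freezing} these variables. A term with no frozen variable is unchanged, a term with only frozen variables becomes zero, and any other term becomes a class in its remaining variables.

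The automorphism $\sigma_{\rL(\cE)}$ is the canonical lift of the map that exchanges $a_1$ and $a_2$. By \eqref{composition}, the class attached to a product of flips $\sigma_P^{ij}$ is the sum of the values of $c$ at the successive configurations of the variables. It depends only on the product of the transpositions in $\mathfrak S_k$. Thus the relations $\sigma_P^{12}=\sigma_P^{21}$, $(12)^2=1$ and $(12)(23)=(23)(13)$ give
\begin{gather}
c(a_1,b_1,a_2,b_2)=c(a_2,b_2,a_1,b_1),\label{sym}\\
c(a_1,b_1,a_2,b_2)+c(a_2,b_1,a_1,b_2)=0,\label{inv}\\
c(a_2,b_2,a_3,b_3)+c(a_1,b_1,a_3,b_2)=c(a_1,b_1,a_3,b_3)+c(a_2,b_2,a_1,b_3).\label{braid}
\end{gather}
Likewise, the relation $(12)=(34)(23)(14)(24)(13)$ gives
\begin{align*}
c(a_1,b_1,a_2,b_2)={}&c(a_1,b_1,a_3,b_3)+c(a_2,b_2,a_4,b_4)+c(a_3,b_1,a_2,b_4)\\
&+c(a_4,b_2,a_1,b_3)+c(a_4,b_3,a_3,b_4).
\end{align*}
Freezing $a_3,b_3,a_4,b_4$, we obtain $e_1,\dots,e_4\in\rH^1(\cR)$ such that
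\begin{equation}\label{four terms}
c(a_1,b_1,a_2,b_2)=e_1(a_1,b_1)+e_2(a_2,b_2)+e_3(a_2,b_1)+e_4(a_1,b_2).
\end{equation}

Call a class in $\rH^1(\cR)$ \emph{split} if it has the form $p(a)+q(b)$. If a sum of four terms as in \eqref{four terms} vanishes, then each term is split, as one sees by freezing the two variables that do not occur in it. Hence \eqref{sym} shows that $e_1-e_2$ and $e_3-e_4$ are split, and \eqref{inv} shows that $e_1+e_3$ is split. Put $e=e_3$. We can then write $c=c_0+c'$, where
\begin{align*}
c_0(a_1,b_1,a_2,b_2)&=e(a_2,b_1)+e(a_1,b_2)-e(a_1,b_1)-e(a_2,b_2),\\
c'(a_1,b_1,a_2,b_2)&=p_1(a_1)+q_1(b_1)+p_2(a_2)+q_2(b_2).
\end{align*}

Choose a cocycle representing $e$ and put $Q=\theta_e(\rL(\cE))$. By \eqref{composition},
$$\sigma_Q=(\theta_e\otimes\theta_e)\,\sigma_{\rL(\cE)}\,(\theta_e\otimes\theta_e)^{-1}=\sigma_{\rL(\cE)}\theta_{c_0}.$$
So $c_0$ also satisfies \eqref{sym} and \eqref{braid}, and therefore so does $c'$. For $c'$, equation \eqref{braid} reads
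$$p_2(a_3)+q_2(b_2)=p_2(a_1)+q_2(b_3).$$
Freezing all variables but one gives $p_2=0$ and $q_2=0$. In the same way, \eqref{sym} then gives $p_1=0$ and $q_1=0$. Thus $\sigma_P$ and $\sigma_Q$ agree modulo inner automorphisms, and $P\sim Q$ by Proposition \ref{flip criterion}.
\end{proof}

\section{Proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}\label{proofs}

\subsection*{Construction of the factors $M_0$ and $M_1$}

We use the notation $X,\Sigma,\cC$ of Section \ref{tail}. Define a measure preserving involution $\zeta$ of $X$ by
$$\zeta(x)_{n,0}=x_{n,0},\qquad\zeta(x)_{n,i}=x_{n,0}\,x_{n,i}\quad(i\in F_n).$$
It normalizes $\Sigma$. Let $\F(I)$ be the free group on the set $I=\cC\sqcup\{\zeta\}$. It acts on $X$, and it acts on $\Sigma$ by conjugation. Put
$$G=(\Sigma\rtimes\F(I))*\Z,$$
and extend the action on $X$ to $G$ by letting $\Z$ act trivially. Using the Bernoulli action on $\{0,1\}^G$ with the uniform product measure, define
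$$A=\rL^\infty(X\times\{0,1\}^G),\qquad M_0=A\rtimes G.$$
We denote the canonical unitaries of $M_0$ by $u_g$.

Let $D=\rL^\infty(\prod_nF_n)$, again with the uniform product measure. Define self-adjoint unitaries $V_n\in\rL^\infty(X)\ovt D$ and $z_n\in\rL^\infty(X)$ by
$$V_n(x,s)=\prod_{k=1}^nx_{k,s_k},\qquad z_n(x)=\prod_{k=1}^nx_{k,0}.$$

\begin{lem}\label{limits}
For every $g\in G$, there are $a_n\in\cU(\rL^\infty(X))$ such that $V_na_nu_gV_n$ converges in $\|\cdot\|_2$ to a unitary $w_g\in M_0\ovt D$. This limit is unique up to left multiplication by $\cU(\rL^\infty(X))$. For $g\in\Sigma\cup\cC$, we may take $a_n=1$. For $g=\zeta$, we may take $a_n=z_n$.
\end{lem}

\begin{proof}
Let $g\in\Sigma\cup\cC\cup\Z$. The measures of the sets $\{(x,s):x_{k,s_k}\neq(g^{-1}x)_{k,s_k}\}$, for $k\geq1$, add up to $\int d(x,gx)\,{\rm d}\mu<+\infty$. By the Borel-Cantelli lemma, $V_n\,g(V_n)$ converges almost everywhere. Hence $V_nu_gV_n=V_n\,g(V_n)\,u_g$ converges. Since $\zeta(V_n)=z_nV_n$, we have $V_nz_nu_\zeta V_n=u_\zeta$ for all $n$. The set of all $g$ for which a sequence $(a_n)_n$ exists is a subgroup, so it equals $G$. Finally, if $(a_n)_n$ and $(a_n')_n$ give the limits $w$ and $w'$, then $a_n'a_n^*\to w'w^*$.
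\end{proof}

Fix such unitaries $w_g$, using the stated choices on $\Sigma\cup\cC\cup\{\zeta\}$, and define
$$M_1=\bigl(A\cup\{w_g:g\in G\}\bigr)''\subset M_0\ovt D.$$
We have $w_g\in\cU(A\ovt D)u_g$ and $w_gw_h\in\cU(\rL^\infty(X))w_{gh}$. Thus $M_1$ is the crossed product of $A$ by $G$, twisted by a $2$-cocycle with values in $\cU(\rL^\infty(X))$. Taking limits gives, for $g,h\in\Sigma$ and $\xi\in\cC$,
\begin{equation}\label{relations}
w_gw_h=w_{gh},\qquad w_\xi\,w_{\xi^{-1}g\xi}\,w_\xi^*=w_g,\qquad w_\zeta\,w_{\zeta^{-1}g\zeta}\,w_\zeta^*=c_gw_g,
\end{equation}
where $c_g=\lim_nz_n\,g(z_n)$. As a cocycle of $\cT$, we have $c=\prod_n\partial x_{n,0}$. By Lemma \ref{product cocycle}, $c$ is not a coboundary on $X$.

For every countable subset $L\subset I$, put
$$G_L=(\Sigma\rtimes\F(L))*\Z,\qquad A_L=\rL^\infty(X\times\{0,1\}^{G_L}).$$
Let $M_0(L)$ be generated by $A_L$ and $(u_g)_{g\in G_L}$, and let $M_1(L)$ be generated by $A_L$ and $(w_g)_{g\in G_L}$. The action $G_L\curvearrowright X\times\{0,1\}^{G_L}$ is a free ergodic pmp action of a nonamenable group. Hence each $M_j(L)$ is a nonamenable ${\rm II_1}$ factor with separable predual and with Cartan subalgebra $A_L$. We will use two properties of these subfactors.
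\begin{itemize}
\item Every countable subset of $M_j$ is contained in some $M_j(L)$.
\item For an increasing sequence $(L_k)_k$, the algebras $M_j(L_k)$ generate $M_j(\bigcup_kL_k)$.
\end{itemize}
In particular, $M_0$ and $M_1$ are ${\rm II_1}$ factors. Their preduals are nonseparable because $G$ is uncountable. Moreover,
\begin{equation}\label{commutant}
A_L'\cap M_j=A.
\end{equation}
Indeed, the $g$th Fourier coefficient $a_g$ of an element of $A_L'\cap M_j$ satisfies $(a-g(a))a_g=0$ for all $a\in A_L$. If $g\neq1$, then almost every $y\in\{0,1\}^G$ satisfies $y_h\neq y_{gh}$ for some $h\in G_L$, since $G_L$ is infinite. So $a_g=0$.

\subsection*{Proof of Theorem \ref{thmA}}

We divide the proof into three lemmas.

\begin{lem}\label{lemma prime}
The factors $M_0$ and $M_1$ are prime.
\end{lem}

\begin{proof}
Assume that $M_j=P\ovt Q$ with $P,Q$ infinite dimensional. Every countable subset of $M_j$ is contained in the tensor product of countably generated subalgebras of $P$ and $Q$. We can therefore choose increasing sequences of countable sets $L_k$ and of infinite dimensional countably generated subalgebras $P_k\subset P$ and $Q_k\subset Q$ such that
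$$P_k\ovt Q_k\subset M_j(L_k)\subset P_{k+1}\ovt Q_{k+1}.$$
For $L=\bigcup_kL_k$, we get $M_j(L)=(\bigvee_kP_k)\ovt(\bigvee_kQ_k)$, so $M_j(L)$ is not prime. But $M_j(L)$ is the amalgamated free product over $A_L$ of the subalgebras corresponding to $\Sigma\rtimes\F(L)$ and $\Z$. This contradicts Theorem \ref{prime CH}.
\end{proof}

\begin{lem}\label{lemma isomorphic}
If $N$ is a ${\rm II_1}$ factor with separable predual and property Gamma, then $M_0\ovt N\cong M_1\ovt N$.
\end{lem}

\begin{proof}
Let $(y_j)_j$ be a $\|\cdot\|_2$-dense sequence in the unit ball of $N$. We inductively choose partitions of unity $(p_{n,i})_{i\in F_n}$ in $N$, consisting of projections of trace $2^{-n}$, that commute with and are independent from the previous ones and that satisfy
$$\sum_{i\in F_n}\|[p_{n,i},y_j]\|_2\leq2^{-n}\quad\text{for all }j\leq n.$$
To do so, recall that $N'\cap N^{\mathcal W}$ is diffuse for every free ultrafilter $\mathcal W$ on the integers \cite{Di69}. Take in it a partition of unity $(q_i)_{i\in F_n}$ with equal traces. Since $N$ is a factor, $\tau(eq_i)=2^{-n}\tau(e)$ for each minimal projection $e$ of the algebra generated by the previous partitions. Lift each partition $(eq_i)_i$ to a sequence of partitions of $e$ with the same traces, sum over $e$, and take a suitable term of the resulting sequence.

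These partitions give a trace preserving embedding $D\subset N$, under which $V_n=U_1\cdots U_n$ with $U_n=\sum_ix_{n,i}\otimes p_{n,i}$. For $n\geq\max(j,2)$, we have
$$\|V_ny_jV_n-V_{n-1}y_jV_{n-1}\|_2=\|[U_n,y_j]\|_2\leq2^{-n}.$$
Hence $\Ad(V_n)$ converges pointwise in $\|\cdot\|_2$ on $A\ovt N$ to a trace preserving $*$-homomorphism $\Theta$ that fixes $A$ pointwise. Each $\Ad(V_n)$ is an isometric involution, so $\Theta^2=\id$. Thus $\Theta$ is an automorphism of $A\ovt N$.

Regard $M_1\subset M_0\ovt D\subset M_0\ovt N$. For $y\in N$, the element $V_nyV_n$ commutes with $V_nM_0V_n$. By Lemma \ref{limits}, it follows that $\Theta(N)$ commutes with $M_1$. The algebra generated by $M_1$ and $\Theta(N)$ contains $\Theta(A\ovt N)=A\ovt N$ and all the $w_g$, and hence all the $u_g$. So the commuting subfactors $M_1$ and $\Theta(N)$ generate the ${\rm II_1}$ factor $M_0\ovt N$. Therefore $M_0\ovt N\cong M_1\ovt\Theta(N)$.
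\end{proof}

\begin{lem}\label{lemma not isomorphic}
The factors $M_0$ and $M_1$ are not stably isomorphic.
\end{lem}

\begin{proof}
Assume by contradiction that there is an isomorphism $\pi:M_1\to p(M_0\otimes\mathbf M_k)p$. We may take the projection $p$ in $\rL^\infty(X)\otimes\C^k$. By a back and forth argument as in Lemma \ref{lemma prime}, there is a countable set $L$ such that $\pi(M_1(L))=p(M_0(L)\otimes\mathbf M_k)p$. By Theorem \ref{Cartan Io}, after composing $\pi$ with an inner automorphism, we have $\pi(A_L)=(A_L\otimes\C^k)p$. Put $B=A\otimes\C^k$. Taking relative commutants and using \eqref{commutant}, we get $\pi(A)=Bp$.

Write $M_0\otimes\mathbf M_k=B\rtimes(G\times\Z/k\Z)$, and let $\mathcal N$ be the normalizer of $Bp$ in $p(M_0\otimes\mathbf M_k)p$. Since the action is free, the Fourier coefficients of an element of $\mathcal N$ are partial isometries with disjoint supports. Hence every element of $\mathcal N$ is uniquely the product of an element of $\cU(Bp)$ and an element of $\mathcal N$ with nonnegative Fourier coefficients. The elements of the latter kind form a subgroup. So the quotient map $\mathcal N\to\mathcal N/\cU(Bp)$ has a homomorphic section. Transporting this section by $\pi$, we find $a_g\in\cU(A)$ such that $g\mapsto a_gw_g$ is a homomorphism on $G$.

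By the first relation in \eqref{relations}, $b=(a_g)_{g\in\Sigma}$ is a cocycle of $\Sigma\curvearrowright A$. The other two relations give, for $g\in\Sigma$ and $\xi\in\cC$,
$$b_g=a_\xi\,g(a_\xi^*)\,(\xi\cdot b)_g,\qquad b_g=a_\zeta\,g(a_\zeta^*)\,(\zeta\cdot b)_g\,c_g.$$
Thus, in $\rH^1(\Sigma,\cU(A))$,
\begin{equation}\label{classes}
[\xi\cdot b]=[b]\quad\text{for all }\xi\in\cC,\qquad[\zeta\cdot b]\,[c]=[b].
\end{equation}

Enlarge $L$ so that $b$ takes its values in $A_L$, and choose $\xi\in\cC\setminus L$. Then $b$ is a cocycle on $X\times\{0,1\}^{G_L}$. Since $\xi G_L\cap G_L=\emptyset$, the cocycle $\x\cdot b$ is defined on $X\times\{0,1\}^{G\setminus G_L}$. The two Bernoulli actions of $\Sigma$ appearing here are weakly mixing. By Lemma \ref{weak mixing}(2), $b$ is cohomologous to a cocycle $b_0$ on $X$. By Lemma \ref{weak mixing}(1), the identities \eqref{classes} hold for $b_0$ in the cohomology of $\Sigma\curvearrowright X$.

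Theorem \ref{invariant classes} now shows that $b_0$ is a coboundary. By the second identity in \eqref{classes}, so is $c$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Lemmas \ref{lemma prime}, \ref{lemma isomorphic} and \ref{lemma not isomorphic} give the first assertion. For the second, let $\F_2$ act diagonally on the product of a Bernoulli shift and an irrational rotation, using a surjection $\F_2\to\Z$, and let $N$ be the crossed product. The action is free and ergodic but not strongly ergodic, so $N$ is a ${\rm II_1}$ factor with property Gamma. It is prime by Theorem \ref{prime CH}. Thus $M_0\ovt N\cong M_1\ovt N$ are two prime factorizations. The factor $M_0$ is not stably isomorphic to $M_1$, nor to $N$, which has separable predual.
\end{proof}

\subsection*{Proofs of Theorems \ref{thmB} and \ref{thmC}}

From now on, $\Gamma\curvearrowright(X,\mu)$ is an admissible action. We may assume that $\mu$ is a probability measure. We denote by $\cR$ the orbit equivalence relation and by $\omega:\cR\to\Gamma$ the tautological cocycle. Put $A=\rL^\infty(X)$ and $M=\rL(\cR)$. We write $x\approx y$ when $x$ and $y$ lie in the same orbit. All identities between points are meant almost everywhere.

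\begin{proof}[Proof of Theorem \ref{thmB}]
The action $\Gamma\times\Gamma\curvearrowright X\times X$ is admissible. By Theorem \ref{Cartan HV}, some inner perturbation of $\sigma_P$ globally preserves $A\ovt A$. It induces an automorphism $\Delta$ of $\cR\times\cR$. Denote by $x*y$ the first coordinate of $\Delta(x,y)$. The map $(x,y)\mapsto x*y$ sends $\mu\otimes\mu$ to a measure equivalent to $\mu$.

Since $\sigma_P$ commutes with $\sigma_M$, we have $\Delta(x,y)\approx(x*y,y*x)$. The relation $\sigma_P^{12}\sigma_P^{23}=\sigma_P^{23}\sigma_P^{13}$ gives $\Delta^{12}\Delta^{23}(z,x,y)\approx\Delta^{23}\Delta^{13}(z,x,y)$. Comparing first coordinates yields the first of the identities
\begin{equation}\label{band}
z*(x*y)\approx z*y,\qquad(x*y)*z\approx x*z.
\end{equation}
The second one follows by applying the same argument to $\sigma_Q=\sigma_M\sigma_P$.

The cocycle $(\omega\times\omega)\circ\Delta:\cR\times\cR\to\Gamma\times\Gamma$ has $2n$ components, each with values in some $\Gamma_i$. By admissibility and (H3), no component of $\omega\times\omega$ admits an equivariant map to $\Prob(\partial\Gamma_i)$. This remains true after composing with $\Delta$. By Proposition \ref{dichotomy}, each component is cohomologous to a cocycle that factors through one of the two copies of $\cR$. Hence there are subsets $S,T\subset\{1,\dots,n\}$ such that $(\omega\times\omega)\circ\Delta$ is cohomologous to $\omega_1\times\omega_2$, where
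$$\omega_1:\cR\to\Lambda_1=\Gamma_{S^c}\times\Gamma_{T^c},\qquad\omega_2:\cR\to\Lambda_2=\Gamma_S\times\Gamma_T,$$
and $\Gamma\times\Gamma$ is identified with $\Lambda_1\times\Lambda_2$.

We first show that $S$ is splitting. Taking Mackey ranges gives a decomposition $A\ovt A=B_1\ovt B_2$ in which $\Lambda_j$ acts ergodically on $B_j$ and trivially on the other algebra. Therefore
$$B_1=(A\ovt A)^{\Lambda_2}=A_{S^c}\ovt A_{T^c},\qquad B_2=(A\ovt A)^{\Lambda_1}=A_S\ovt A_T.$$
So $A_S$ and $A_{S^c}$ are in tensor product position, and $(A_S\vee A_{S^c})\ovt(A_T\vee A_{T^c})=A\ovt A$. Thus $A=A_S\ovt A_{S^c}$. We write $X=X_S\times X_{S^c}$ and $x=(x_S,x_{S^c})$.

We next identify $\Delta$. The cohomology relation above provides a measurable map $\gamma:X\times X\to\Gamma$ with the following property. Moving $x$ in its orbit moves the point $\gamma(x,y)(x*y)$ by an element of $\Gamma_{S^c}$, and moving $y$ in its orbit moves this point by an element of $\Gamma_S$. By ergodicity, its $X_S$-coordinate depends only on $y$, and its $X_{S^c}$-coordinate depends only on $x$. Hence
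$$x*y\approx(f(y),f'(x))$$
for measurable maps $f:X\to X_S$ and $f':X\to X_{S^c}$. By \eqref{band},
$$f(x*y)\approx f(y)\approx(x*y)_S,\qquad f'(x*y)\approx f'(x)\approx(x*y)_{S^c}.$$
It follows that $f(w)\approx w_S$ and $f'(w)\approx w_{S^c}$ for almost every $w\in X$. Therefore
$$\Delta(x,y)\approx\bigl((y_S,x_{S^c}),(x_S,y_{S^c})\bigr).$$
Thus $\sigma_P=\sigma_{M_S}\theta_c$ modulo inner automorphisms, for some $c\in\rZ^1(\cR\times\cR)$. Proposition \ref{untwisting} gives $e\in\rZ^1(\cR)$ such that $P\sim\theta_e(M_S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $S$ and $T$ be splitting sets. Taking fixed points in $A=A_S\ovt A_{S^c}$ gives
$$A_T=A_{S\cap T}\ovt A_{S^c\cap T},\qquad A_{T^c}=A_{S\cap T^c}\ovt A_{S^c\cap T^c}.$$
So $A$ is the tensor product of these four algebras, and $S\cap T$ is splitting. The splitting sets therefore form a Boolean algebra. Its atoms $S_1,\dots,S_m$ partition $\{1,\dots,n\}$, and $M=M_{S_1}\ovt\cdots\ovt M_{S_m}$.

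For a nonempty splitting set $S$, the action $\Gamma_S\curvearrowright X_S$ is admissible, and its splitting sets are the splitting sets of $\Gamma\curvearrowright X$ contained in $S$. In particular, $M_S$ is not of type ${\rm I}$. By Theorem \ref{thmB}, $M_S$ is prime if and only if $S$ is an atom.

We prove uniqueness by induction on $m$. By Lemma \ref{stable}, we may assume that $M=P_1\ovt\cdots\ovt P_k$. Theorem \ref{thmB} gives a splitting set $S$ such that $P_1$ is stably isomorphic to $M_S$ and $P_2\ovt\cdots\ovt P_k$ is stably isomorphic to $M_{S^c}$. Since $P_1$ is prime, $S$ is an atom. The factor $M_{S^c}$ is of type ${\rm I}$ exactly when $m=1$, and $P_2\ovt\cdots\ovt P_k$ is of type ${\rm I}$ exactly when $k=1$. This settles the case $m=1$. If $m\geq2$, then $k\geq2$, and we conclude by applying the induction hypothesis to $\Gamma_{S^c}\curvearrowright X_{S^c}$.
\end{proof}

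\begin{thebibliography}{AHHM18}

\bibitem[Ad94a]{Ad94a} S. Adams, \emph{Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups.} Topology \textbf{33} (1994).

\bibitem[Ad94b]{Ad94b} S. Adams, \emph{Indecomposability of equivalence relations generated by word hyperbolic groups.} Topology \textbf{33} (1994).

\bibitem[AHHM18]{AHHM18} H. Ando, U. Haagerup, C. Houdayer, A. Marrakchi, \emph{Structure of bicentralizer algebras and inclusions of type ${\rm III}$ factors.} Math. Ann. \textbf{376} (2020).

\bibitem[BO08]{BO08} N.P. Brown, N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations.} Graduate Studies in Mathematics \textbf{88}, American Mathematical Society, 2008.

\bibitem[CH08]{CH08} I. Chifan, C. Houdayer, \emph{Bass-Serre rigidity results in von Neumann algebras.} Duke Math. J. \textbf{153} (2010).

\bibitem[Di69]{Di69} J. Dixmier, \emph{Quelques propri\'et\'es des suites centrales dans les facteurs de type ${\rm II_1}$.} Invent. Math. \textbf{7} (1969).

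\bibitem[Dr19]{Dr19} D. Drimbe, \emph{Prime ${\rm II_1}$ factors arising from actions of product groups.} J. Funct. Anal. \textbf{278} (2020).

\bibitem[FHKT13]{FHKT13} I. Farah, D. Hathaway, T. Katsura, A. Tikuisis, \emph{A simple C$^*$-algebra with finite nuclear dimension which is not $\mathcal Z$-stable.} M\"unster J. Math. \textbf{7} (2014).

\bibitem[FM75]{FM75} J. Feldman, C.C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. I, II.} Trans. Amer. Math. Soc. \textbf{234} (1977).

\bibitem[GTW03]{GTW03} E. Glasner, B. Tsirelson, B. Weiss, \emph{The automorphism group of the Gaussian measure cannot act pointwise.} Israel J. Math. \textbf{148} (2005).

\bibitem[HK05]{HK05} G. Hjorth, A.S. Kechris, \emph{Rigidity theorems for actions of product groups and countable Borel equivalence relations.} Mem. Amer. Math. Soc. \textbf{177} (2005).

\bibitem[Ho15]{Ho15} D. Hoff, \emph{Von Neumann algebras of equivalence relations with nontrivial one-cohomology.} J. Funct. Anal. \textbf{270} (2016).

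\bibitem[HI15]{HI15} C. Houdayer, Y. Isono, \emph{Unique prime factorization and bicentralizer problem for a class of type ${\rm III}$ factors.} Adv. Math. \textbf{305} (2017).

\bibitem[HM26]{HM26} C. Houdayer, A. Marrakchi, \emph{The classification of flows on ${\rm II_1}$ factors and Connes' bicentralizer problem.} arXiv:2609.11462.

\bibitem[HV12]{HV12} C. Houdayer, S. Vaes, \emph{Type ${\rm III}$ factors with unique Cartan decomposition.} J. Math. Pures Appl. \textbf{100} (2013).

\bibitem[Io12]{Io12} A. Ioana, \emph{Cartan subalgebras of amalgamated free product ${\rm II_1}$ factors.} Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem[IM19]{IM19} Y. Isono, A. Marrakchi, \emph{Tensor product decompositions and rigidity of full factors.} Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022); arXiv:1905.09974.

\bibitem[Oz04]{Oz04} N. Ozawa, \emph{A Kurosh-type theorem for type ${\rm II_1}$ factors.} Int. Math. Res. Not. (2006).

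\bibitem[OP03]{OP03} N. Ozawa, S. Popa, \emph{Some prime factorization results for type ${\rm II_1}$ factors.} Invent. Math. \textbf{156} (2004).

\bibitem[Po05]{Po05} S. Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups.} Invent. Math. \textbf{170} (2007).

\bibitem[PV12]{PV12} S. Popa, S. Vaes, \emph{Unique Cartan decomposition for ${\rm II_1}$ factors arising from arbitrary actions of hyperbolic groups.} J. Reine Angew. Math. \textbf{694} (2014).

\bibitem[UF26]{UF26} \emph{Unique factorization theorems for free and tensor products of type ${\rm II_1}$ factors without separable masas.} arXiv:2612.10979.

\end{thebibliography}

\end{document}
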